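\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\M}{\mathcal{M}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Coarse and uniform embeddings into Schatten classes]{Coarse and uniform embeddings of noncommutative $L^p$-spaces into Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $1\leq p,q<2$ and let $\M$ be a von Neumann algebra with separable predual. We prove that $L^q(\M)$ embeds coarsely, or uniformly, into the Schatten class $S^p$ if and only if either $\M$ is subhomogeneous, or $q=p$ and $\M$ is the direct sum of a subhomogeneous algebra and an atomic algebra. In particular, $L^p(0,1;S^p)$, the $L^p$-space of the hyperfinite ${\rm II}_1$ factor and $S^q$, $p<q<2$, admit no such embedding, although they are finitely representable in $S^p$. Next, let $\Sigma^p$ be the $\ell^p$-sum of the finite dimensional Schatten classes $S^p_n$. We obtain the analogous characterization for embeddings into $\Sigma^p$. It shows that $S^p$ embeds neither coarsely nor uniformly into $\Sigma^p$.
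\end{abstract}

\vskip 0.6cm
\noindent
{\it 2020 Mathematics Subject Classification:} Primary 46L51, 46B85, secondary 46B80, 46B04.

\smallskip
\noindent
{\it Key words:} Schatten classes, noncommutative $L^p$-spaces, coarse embeddings, uniform embeddings, isometries.

\section{Introduction}

Let $1\leq p,q\leq 2$. It is classical that $L^q(0,1)$ embeds into $\ell^p$ both coarsely and uniformly. Indeed, the metric $\norm{x-y}_q^{q/2}$ is Hilbertian, and Gaussian kernels combined with the Mazur map yield a uniform embedding \cite[Chapters 8 and 9]{BL} and a coarse embedding \cite{No} of $\ell^2$ into $\ell^p$. In this range, such embeddings therefore detect neither the exponent nor the atoms of the measure space. We refer to \cite{BaL} for a recent account of the subject.

The noncommutative counterpart of $\ell^p$ is the Schatten class $S^p$, and the problem arises of deciding which noncommutative $L^q$-spaces embed into it. Linear embeddings have been studied in depth, see in particular \cite{AL,HRS,Ju}. For nonlinear ones the route through Hilbert space is closed: it follows from \cite{AMM,Ran} that $S^q$, $q\neq2$, embeds neither uniformly nor coarsely into $\ell^2$. The main known obstruction is metric cotype. It shows that $\ell^q$, $q>2$, does not embed into $S^p$ for $p\leq2$. This is due to Mendel and Naor \cite{MN} for $p>1$. The case $p=1$, asked for by Giladi, Mendel and Naor \cite{GMN}, was recently settled by Jiao, Luo and Wu \cite{JLW}.

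Cotype gives no information when $q<2$. In fact, no invariant built on finite configurations of points can decide whether $L^p(0,1;S^p)$ embeds into $S^p$. This space is finitely representable in $S^p$, so all its locally finite subsets admit bi-Lipschitz embeddings into $S^p$, by \cite{Os}. The same is true of the $L^p$-space of the hyperfinite ${\rm II}_1$ factor and, by Junge's noncommutative stable laws \cite{Ju}, of $S^q$ for $p<q<2$. The known obstructions of a non-local nature do not answer the question either. Those of \cite{KR} require a linear lower bound at large distances, and those of \cite{BLS} concern targets into which $\ell^2$ does not embed. To our knowledge, the problem was open for all these spaces.

We solve it for all von Neumann algebras. Let $1\leq p,q<2$ and let $\M$ have a separable predual. We show that $L^q(\M)$ embeds coarsely into $S^p$ if and only if it embeds uniformly, if and only if either $\M$ is subhomogeneous, or $q=p$ and $\M$ is the direct sum of a subhomogeneous algebra and an atomic algebra. Thus, as soon as $\M$ contains matrix algebras of all sizes, both the exponent and the atoms are detected. The substance of this result lies in the range $q\geq p$, the case $q<p$ being local and easier.

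Our starting point is the method by which Arhancet, Kriegler, Le Merdy and Zadeh \cite{AKLZ} described isometric Fourier multipliers. An isometry of a noncommutative $L^p$-space, $p\neq2$, is separating, hence is governed by a Jordan homomorphism. This structure can be carried to the exponent $2$, where Fourier analysis is available. We apply this principle to representations of unitary groups, obtained by averaging a given embedding as in \cite{AMM,NP}. The character theory of $U(n)$ then shows that the embedding is almost additive, and grows linearly, in certain directions. This has no commutative analogue, and it is established in Section 3. It makes the approximate midpoint method of Enflo (see \cite[Chapter 10]{BL} and \cite{KR}) applicable to coarse embeddings. In Section 4 we combine that method with concentration of measure to prove the characterization above.

Section 5 deals with the space $\Sigma^p=(\bigoplus_{n\geq1}S^p_n)_{\ell^p}$. We show that the same characterization holds for embeddings into $\Sigma^p$, provided that the atomic summand is required to be finite.

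\section{Preliminaries on embeddings and isometries}

We refer to \cite{PX} for noncommutative $L^p$-spaces. For algebras which are not semifinite we use Haagerup's construction, which only enters the proofs through Lemma \ref{Subspaces}. The operator norm is denoted by $\norm{\,\cdot\,}_\infty$. A von Neumann algebra is subhomogeneous if it is a finite direct sum of algebras $M_n\otimes\mathcal A$ with $\mathcal A$ abelian. It is atomic if it is a direct sum of type I factors, and diffuse if it has no minimal projection. Every $\M$ splits as $\M_a\oplus\M_d$, with $\M_a$ atomic and $\M_d$ diffuse.

A map $f\colon X\to Y$ between Banach spaces is a coarse embedding if
$$
\rho_1(\norm{x-y})\leq\norm{f(x)-f(y)}\leq\rho_2(\norm{x-y}),\qquad x,y\in X,
$$
for some nondecreasing $\rho_1,\rho_2\colon[0,\infty)\to[0,\infty)$ with $\rho_1(t)\to\infty$ as $t\to\infty$. It is a uniform embedding if it is injective and both $f$ and $f^{-1}$ are uniformly continuous. The next notion allows us to treat the two cases at once.

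\begin{definition}
Let $K,R\geq1$. A Borel map $f$ with separable range, from a metric space into a Banach space, is a $(K,R)$-map if
$$
\norm{f(x)-f(y)}\leq1+{\rm dist}(x,y)
$$
for all $x,y$, and $\norm{f(x)-f(y)}\geq K$ whenever ${\rm dist}(x,y)\geq R$.
\end{definition}

\begin{lemma}\label{Gap}
If a separable Banach space $X$ embeds coarsely or uniformly into $Y$, then for every $K\geq 1$ there exist $R\geq1$ and a $(K,R)$-map from $X$ into $Y$.
\end{lemma}

\begin{proof}
In either case, after dilating the variable and the values of the embedding $f$, we find $R\geq2$ such that $\norm{f(x)-f(y)}\leq1$ if $\norm{x-y}\leq2$, and $\norm{f(x)-f(y)}\geq K$ if $\norm{x-y}\geq R-1$. Compose $f$ with a countably valued Borel map $X\to X$ which moves each point by at most $\frac12$. The new map has increments at most $1$ on pairs at distance at most $1$. Subdividing segments, we see that it is a $(K,R)$-map.
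\end{proof}

\begin{lemma}\label{Subspaces}
Let $\M$ have a separable predual, let $1\leq q<\infty$ and let $n\geq1$.
\begin{itemize}
\item[(1)] If $\M_d$ is not subhomogeneous, then $L^q(\M)$ contains $L^q(0,1;S^q_n)$ isometrically.
\item[(2)] If $\M$ is not subhomogeneous, then $L^q(\M)$ contains $\ell^q(S^q_n)$ isometrically.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By the type decomposition, $\M_d$ contains $n$ non-zero, orthogonal and equivalent projections. Hence it has a corner $M_n\otimes\mathcal N$ with $\mathcal N$ diffuse. By \cite[Lemma 2.1]{HU}, $\mathcal N$ has a faithful normal state with diffuse centralizer. This centralizer contains a copy $\mathcal A$ of $L^\infty(0,1)$ on which the state is the Lebesgue integral. The density $h\in L^1(\mathcal N)$ of the state commutes with $\mathcal A$. Therefore $x\mapsto x(1\otimes h^{1/q})$, defined on $M_n\otimes\mathcal A$, extends to the desired isometry.

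(2) Either (1) applies, or $\M_a=\bigoplus_jB(H_j)$ with $\sup_j\dim H_j=\infty$. The result is clear in both cases.
\end{proof}

Let now $\M$ be semifinite and let $1\leq p<2$. The Mazur map is defined by $\Phi(a)=u|a|^{p/2}$, where $a=u|a|$ is the polar decomposition. It is a homeomorphism from $L^p(\M)$ onto $L^2(\M)$, and $\norm{\Phi(a)}_2^2=\norm a_p^p$. By a theorem of Ricard \cite{Ri}, there is a constant $C_0$, depending only on $p$, such that
\begin{equation}\label{Mazur}
C_0^{-1}\norm{a-a'}_p\leq\norm{\Phi(a)-\Phi(a')}_2\leq C_0\norm{a-a'}_p^{p/2}
\end{equation}
for all unit vectors $a,a'\in L^p(\M)$.

Let $T$ be a linear isometry of $L^p(\M)$. By \cite{Ye} (see \cite[Section 2]{AKLZ}), $T$ is separating and has a Yeadon triple $(w,B,J)$. This means that $T(a)=wBJ(a)$ on $\M\cap L^p(\M)$, where $J$ is a normal Jordan $*$-homomorphism, $B$ is a positive operator commuting with the range of $J$, and $w$ is a partial isometry such that $w^*w=J(1)$ is the support of $B$. The following form of the passage to the exponent $2$ is known, see \cite{BFGM,Ol}.

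\begin{lemma}\label{Transfer}
The map $\Phi T\Phi^{-1}$ is a linear isometry of $L^2(\M)$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the space of all $a\in\M$ whose support has finite trace. It is dense in $L^2(\M)$ and $\Phi(\mathcal D)=\mathcal D$. The map $J$ preserves the products $xy^*x$, hence the expressions $a(a^*a)^j$. Approximating $t^{p/2}$ by odd polynomials, we get $J(\Phi(a))=\Phi(J(a))$ for $a\in\mathcal D$. Thus $\Phi(T(a))=wB^{p/2}J(\Phi(a))$. So $\Phi T\Phi^{-1}$ is linear on $\mathcal D$. It is also continuous and norm preserving.
\end{proof}

For $x=(x_1,\ldots,x_N)\in M_n^N$, we set
$$
|x|_q=\Bigl(\frac1{nN}\sum_{j=1}^N\tr|x_j|^q\Bigr)^{1/q}.
$$
Then $|x|_q\leq|x|_2\leq\norm x_\infty$ for $q\leq2$. Compact groups carry their normalized Haar measure. Two points of $U(n)^N$ which differ in at most $\eta N$ components are at distance at most $2\sqrt\eta$ for $|\cdot|_2$. Hence concentration of product measures for the Hamming metric \cite[Chapter 1]{Led} gives the following.

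\begin{lemma}\label{Concentration}
Let $a,\eta,\eta'>0$. If $N$ is large enough, then for every Borel subset of $U(n)^N$ of measure at least $a$, its open $\eta$-neighborhood for $|\cdot|_2$ has measure at least $1-\eta'$.
\end{lemma}

From now on we fix $1\leq p,q<2$.

\section{Isometric representations of unitary groups}

Let $k,N\geq1$, let $n=2k$ and let $G=U(n)^N$. We let $\mathfrak h\subset M_n^N$ be the space of all elements whose components have the form $Z\oplus0$, with $Z\in M_k$ real, diagonal and of trace zero.

Suppose that $2d$ divides $k$, and split $\{1,\ldots,k\}$ into $d$ intervals of equal length. Let $E_j\in\mathfrak h$ be the element each component of which has diagonal entries $1$ on the first half of the $j$-th interval, $-1$ on its second half, and $0$ elsewhere. Then $E_1,\ldots,E_d$ are conjugate under $G$ and, for all signs $\varepsilon_j=\pm1$,
\begin{equation}\label{Ej}
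|E_j|_q\leq d^{-1/q},\qquad\Bigl\Vert\sum_j\varepsilon_jE_j\Bigr\Vert_\infty=1,\qquad\Bigl|\sum_j\varepsilon_jE_j\Bigr|_q\geq\frac12.
\end{equation}

The point of the next theorem is that the lower bound is linear in $s$, whereas the assumption only provides the constant $K$.

\begin{theorem}\label{Growth}
There is a constant $K=K(p,q)$ such that for all $R\geq1$ and $d\geq1$, there exist $\tau\in(0,1)$ and $s_0\geq1$ with the following property. Let $s\geq s_0$, let $k\geq s^8$ be a multiple of $2d$, let $N\geq1$ and let $\M$ be semifinite. Let $\psi\colon G\to L^p(\M)$ be a $(K,R)$-map for the metric $s|x-y|_q$, and set
$$
c_j(u,v)=\psi(ue^{i\tau E_j}v^*)-\psi(uv^*),\qquad u,v\in G.
$$
Then for all signs $\varepsilon_1,\ldots,\varepsilon_d$,
\begin{equation}\label{Lower}
\Bigl\Vert\sum_{j=1}^d\varepsilon_jc_j\Bigr\Vert_{L^p(G\times G;L^p(\M))}\geq\frac{s\tau}{16R}.
\end{equation}
\end{theorem}

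We need two lemmas. The first one is Hilbertian. Note that the radius $r^{q/2}$ in its conclusion is much larger than the radius $r$ in its assumption.

\begin{lemma}\label{Weights}
Let $0<r\leq1$ and $k\geq256r^{-4}$. Let $\lambda$ be a continuous unitary representation of $U(k)^N$ and let $\xi$ be a unit vector such that $c\mapsto(\lambda(c)\xi\,|\,\xi)$ is a class function. Assume that $\norm{\lambda(c)\xi-\xi}\leq\epsilon$ whenever $|c-1|_q\leq r$. Then
$$
\norm{\lambda(e^{iZ})\xi-\xi}\leq8\epsilon
$$
for all $Z\in M_k^N$ with real diagonal components of trace zero and $\norm Z_\infty\leq r^{q/2}$.
\end{lemma}

\begin{proof}
The class function is positive definite, hence is a countable convex combination of normalized irreducible characters. The corresponding combination of normalized weight multiplicities is a probability $\Pp$ on $\mathbb Z^{kN}$. For any real diagonal $Z$, with entries $z\in\mathbb R^{kN}$, we have
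\begin{equation}\label{Spectral}
\norm{\lambda(e^{iZ})\xi-\xi}^2=\E\bigl|e^{i\langle\mu,z\rangle}-1\bigr|^2,
\end{equation}
where $\mu$ has law $\Pp$. The coordinates form $N$ blocks of length $k$, and $\Pp$ is invariant under permutations within the blocks. Moreover, if $a,b$ lie in the same block, $\pm\mu_a\geq2$ and $\mu_b=0$, then
\begin{equation}\label{Root}
\Pp(\{\mu\mp(e_a-e_b)\})\geq\Pp(\{\mu\}).
\end{equation}
Indeed, in a finite dimensional representation of $\mathfrak{sl}_2$, the lowering operator is injective on the spaces of positive weight. Let $\nu(\mu)$ be the number of non-zero coordinates of $\mu$, and let $|\mu|$ be its Euclidean norm.

Put $m=\lfloor k(r/2)^q\rfloor$ and $\eta=m/k$. Then $r^q/8\leq\eta\leq(r/2)^q$ and $k\geq4\eta^{-2}$. Select $m$ coordinates in each block, uniformly and independently. Let $c$ be the diagonal unitary with independent uniform entries in the unit circle at the selected places, and entries $1$ elsewhere. Then $|c-1|_q\leq2\eta^{1/q}\leq r$. The selection misses the support of a given $\mu$ with probability at most $(1-\eta)^{\nu(\mu)}$. Averaging \eqref{Spectral}, we obtain
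\begin{equation}\label{Support}
\epsilon^2\geq2\,\E\bigl(1-(1-\eta)^\nu\bigr)\geq\E\min(1,\eta\nu).
\end{equation}

For $1\leq j<1/\eta$, let $W_j$ be the set of all $\mu$ with $\nu(\mu)=j$ and $\max_a|\mu_a|\geq2$. For each $\mu\in W_j$, fix $a$ with $|\mu_a|\geq2$. There are at least $k-j$ indices $b$ in the block of $a$ with $\mu_b=0$. For each of them, \eqref{Root} gives a weight $\mu'$ with $\nu(\mu')=j+1$ and $\Pp(\{\mu'\})\geq\Pp(\{\mu\})$. The weight $\mu$ is determined by $\mu'$ and by the pair $(a,b)$ of distinct points of the support of $\mu'$. Hence
$$
(k-j)\,\Pp(W_j)\leq j(j+1)\,\Pp(\nu=j+1).
$$
Furthermore,
$$
\frac{j(j+1)}{k-j}\leq\frac{4j^2}k\leq\eta^2j^2\leq\min(1,\eta(j+1)).
$$
So $\sum_j\Pp(W_j)\leq\epsilon^2$, by \eqref{Support}. Outside the sets $W_j$, we have $\min(1,\eta|\mu|^2)=\min(1,\eta\nu)$. Therefore
\begin{equation}\label{Length}
\E\min(1,\eta|\mu|^2)\leq2\epsilon^2.
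\end{equation}

Finally let $Z$ be as in the statement. Since $z$ has sum zero on each block, the average of $\langle\mu,z\rangle^2$ over the permutations of $\mu$ within the blocks is at most $\frac k{k-1}\norm Z_\infty^2|\mu|^2\leq16\eta|\mu|^2$. By \eqref{Spectral}, Jensen's inequality and \eqref{Length},
$$
\norm{\lambda(e^{iZ})\xi-\xi}^2\leq\E\min(4,16\eta|\mu|^2)\leq32\epsilon^2.\qedhere
$$
\end{proof}

Let $\M$ be semifinite and let $\pi$ be a strongly continuous representation of $G\times G$ by linear isometries of $L^p(\M)$. Let $F\in L^p(\M)$ be fixed by all the $\pi(h,h)$, $h\in G$. We set $b(g)=\pi(g,1)F-F$ for $g\in G$, and $b[A]=b(e^{iA})$ for $A\in\mathfrak h$. Then
\begin{equation}\label{Cocycle}
b(gg')=b(g)+\pi(g,1)b(g')\qquad\hbox{and}\qquad\pi(h,h)b(g)=b(hgh^*).
\end{equation}

\begin{lemma}\label{Additive}
There exist $\beta,t_0\in(0,1)$ and $C_1>0$, depending only on $p$ and $q$, such that the following holds. Assume that $\norm{b(g)}\leq1+s|g-1|_q$ for some $s>0$ and all $g\in G$. If $0<t\leq t_0$ and $k\geq256t^{-8}$, then
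$$
\bigl\Vert b[A+A']-b[A]-b[A']\bigr\Vert\leq C_1\norm{b[A]}^{1-p/2}\,(1+st^{1+\beta})^{p/2}
$$
for all $A,A'\in\mathfrak h$ with $\norm A_\infty,\norm{A'}_\infty\leq t$.
\end{lemma}

\begin{proof}
Let $\beta=(2-q)/8$. Then $1-2\beta>(1+\beta)q/2$ and $5\beta<1$. Put
$$
r=t^{1+\beta},\qquad\sigma=8t^{-2\beta},\qquad\omega=1+sr.
$$
We may choose $t_0$ so that for all $t\leq t_0$,
\begin{equation}\label{Small}
2\sigma t\leq r^{q/2}\qquad\hbox{and}\qquad5\sigma^2t^2\leq r.
\end{equation}
Note that $k\geq256r^{-4}$. Let $g=e^{iA}$ and $y=b(g)$. By \eqref{Cocycle}, the vector to be estimated is $\pi(e^{iA'},1)y-y$, so we may assume that $y\neq0$.

By Lemma \ref{Transfer}, $\pi_2=\Phi\pi(\cdot)\Phi^{-1}$ is a continuous unitary representation of $G\times G$. Let $\xi=\Phi(y/\norm y)$ and $\ell(\gamma)=\norm{\pi_2(\gamma)\xi-\xi}_2$. The function $\ell$ is subadditive and symmetric. Set $\epsilon=C_0(2\omega/\norm y)^{p/2}$.

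By \eqref{Cocycle}, $\norm{b(g')-b(g)}=\norm{b(g^*g')}\leq\omega$ whenever $|g'-g|_q\leq r$. Since $\pi(c,1)y-y=b(cg)-b(g)-b(c)$, the estimate \eqref{Mazur} yields
\begin{equation}\label{First}
\ell(c,1)\leq\epsilon\qquad\hbox{if }|c-1|_q\leq r.
\end{equation}
Next, define $\theta\in(0,\pi/2)$ by $\sin\theta=t^\beta/4$, so that $2\sigma\sin^2\theta=1$. Let $h\in G$ have all its components equal to
$$
\begin{pmatrix}\cos\theta\,I_k&\sin\theta\,I_k\\-\sin\theta\,I_k&\cos\theta\,I_k\end{pmatrix}.
$$
We have $\norm{hgh^*-g}_\infty\leq2\norm{h-1}_\infty\norm{g-1}_\infty\leq r$. Using \eqref{Cocycle} and \eqref{Mazur} again, we get
\begin{equation}\label{Second}
\ell(h,h)\leq\epsilon.
\end{equation}

Let $H\simeq U(k)^N$ be the subgroup of $G$ formed by the elements $1\oplus c$. It commutes with $g$, so $\pi_2(w,w)\xi=\xi$ for all $w\in H$. Hence $c\mapsto(\pi_2(c,1)\xi\,|\,\xi)$ is a class function on $H$. Write $A'=Z\oplus0$ and let $X=0\oplus Z$. By \eqref{First}, \eqref{Small} and Lemma \ref{Weights},
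\begin{equation}\label{Third}
\ell(e^{iaX},1)\leq8\epsilon,\qquad a\in[-2\sigma,2\sigma].
\end{equation}

We now pass from $X$ to $A'$. A direct computation gives $A'=Y_1+Y_2+Y_3$, where
$$
Y_1=\sigma hXh^*,\qquad Y_2=\sigma h^*Xh,\qquad Y_3=-2\sigma\cos^2\theta\,X.
$$
By \eqref{Second} and \eqref{Third}, $\ell(e^{iY_j},1)\leq10\epsilon$ for $j=1,2,3$. For self-adjoint $Y,Y'$, one has
$$
\norm{e^{i(Y+Y')}-e^{iY}e^{iY'}}_\infty\leq\tfrac12\norm{[Y,Y']}_\infty\leq\norm Y_\infty\norm{Y'}_\infty.
$$
Applying this twice, we find that $e^{iA'}=c\,e^{iY_1}e^{iY_2}e^{iY_3}$ with $\norm{c-1}_\infty\leq5\sigma^2t^2\leq r$. Hence $\ell(e^{iA'},1)\leq31\epsilon$, by \eqref{First}. The left inequality in \eqref{Mazur} gives $\norm{\pi(e^{iA'},1)y-y}\leq31C_0\epsilon\norm y$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Growth}]
The space $L^p(G\times G;L^p(\M))$ is the $L^p$-space of a semifinite algebra. Let $\pi$ be the representation of $G\times G$ on it by right translations, and let $F(u,v)=\psi(uv^*)$. Then $F$ is fixed by the $\pi(h,h)$, and $b(g)(u,v)=\psi(ugv^*)-\psi(uv^*)$. Thus $c_j=b[\tau E_j]$ and $\norm{b(g)}\leq1+s|g-1|_q$. Moreover $\norm{b(g)}\geq K$ if $s|g-1|_q\geq R$.

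Put $\alpha=p/2$ and $C_2=C_1\sum_{l\geq0}(2^{-l\alpha}+2^{-l\alpha\beta})$. Take $K\geq2$ with $C_2K^{-\alpha}\leq\frac12$. Given $R$ and $d$, choose first $\tau\leq t_0$ and then $s_0$ so that
\begin{equation}\label{Choice}
8R\tau^\beta\leq1,\qquad s_0\tau\geq4R,\qquad4dC_1\Bigl(\tau^\beta+\frac1{s_0\tau}\Bigr)^\alpha\leq\frac1{16R}.
\end{equation}
Since $k\geq s^8$, Lemma \ref{Additive} applies to all $t\in[2/s,\tau]$.

Let $A=\tau\sum_j\varepsilon_jE_j$. We estimate $b[A]$ from below by a doubling argument, of the kind used in the Hyers--Rassias stability theorem \cite{Ras}. Let $L\geq0$ be the integer such that $4R\leq2^{-L}s\tau<8R$. For $0\leq l\leq L$, set
$$
t_l=2^{l-L}\tau\qquad\hbox{and}\qquad x_l=2^{-l}\norm{b[2^{l-L}A]}.
$$
Since $|e^{ia}-1|\geq|a|/2$ on $[-1,1]$, it follows from \eqref{Ej} that $s|e^{i2^{-L}A}-1|_q\geq R$. Hence $x_0\geq K$. By \eqref{Cocycle}, $x_l\leq x_0$ for all $l$. By \eqref{Choice},
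$$
2^{-l}(1+st_l^{1+\beta})\leq2^{-l}+8Rt_l^\beta\leq2^{-l}+2^{(l-L)\beta}.
$$
Lemma \ref{Additive}, applied with both elements equal to $2^{l-L}A$, therefore gives
$$
x_l-x_{l+1}\leq C_1x_0^{1-\alpha}\bigl(2^{-l\alpha}+2^{(l-L)\alpha\beta}\bigr),\qquad0\leq l<L.
$$
Summing up, we get $x_L\geq x_0-C_2x_0^{1-\alpha}\geq x_0/2\geq1$. Consequently,
\begin{equation}\label{Linear}
\norm{b[A]}\geq2^L\geq\frac{s\tau}{8R}.
\end{equation}

Now take $t=\tau$ in Lemma \ref{Additive}. For elements of $\mathfrak h$ of operator norm at most $\tau$, the values of $b$ have norm at most $2s\tau$. So the defect of additivity is at most
$$
\Delta=2C_1s\tau\Bigl(\tau^\beta+\frac1{s\tau}\Bigr)^\alpha.
$$
We apply this to the partial sums of $A$ and, since $b[0]=0$, to the pairs $(\tau E_j,-\tau E_j)$. We obtain
$$
\Bigl\Vert b[A]-\sum_j\varepsilon_jc_j\Bigr\Vert\leq2d\Delta\leq\frac{s\tau}{16R}.
$$
Together with \eqref{Linear}, this proves \eqref{Lower}.
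\end{proof}

\begin{remark}
Lemma \ref{Additive} holds for arbitrary isometric representations. For the translations used in the last proof, the Yeadon triples are explicit: $w=B=1$ and $J$ is the translation itself. Noncommutativity of the domain is used twice, in \eqref{Root} and in the rotation $h$.
\end{remark}

\section{A characterization of embeddability into $S^p$}

\begin{theorem}\label{Main}
Let $1\leq p,q<2$ and let $\M$ be a von Neumann algebra with separable predual. The following are equivalent.
\begin{itemize}
\item[(i)] $L^q(\M)$ embeds coarsely into $S^p$.
\item[(ii)] $L^q(\M)$ embeds uniformly into $S^p$.
\item[(iii)] Either $\M$ is subhomogeneous, or $q=p$ and $\M$ is the direct sum of a subhomogeneous algebra and an atomic algebra.
\end{itemize}
\end{theorem}

We prepare the proof with two lemmas and a proposition. Fix an increasing sequence of finite rank projections on $\ell^2$ converging strongly to $1$. Below, $P$ stands for one of them and $Q=1-P$. The first lemma is an approximate midpoint principle. It will matter that $s_1$ depends neither on $E$ nor on $f$.

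\begin{lemma}\label{Midpoint}
Let $p<r\leq2$, $\delta>0$ and $s_0\geq1$. There exist $\gamma\in(0,1)$ and $s_1\geq s_0$ with the following property. Let $E$ be a normed space and let $f\colon E\to S^p$ satisfy $\norm{f(x)-f(y)}_p\leq1+\norm{x-y}_E$ for all $x,y$. Then there exist $s\in[s_0,s_1]$, $z,v\in E$ with $\norm v_E\leq1$, and $P$ such that
$$
\norm{Qf(z+sh)Q}_p\leq\delta s\qquad\hbox{whenever}\qquad\max_\pm\norm{v\pm\gamma h}_E\leq1+2\gamma^r.
$$
\end{lemma}

\begin{proof}
Choose $\gamma$ so small that $\kappa=2\gamma^r<1$ and $98\gamma^{r/p-1}\leq\delta$. Let
$$
\Omega(t)=\sup\{\norm{f(x)-f(y)}_p\,:\,\norm{x-y}_E\leq t\}.
$$
For $l\geq0$, put
$$
t_l=\Bigl(\frac2{1+\kappa}\Bigr)^l\frac{s_0}\gamma\qquad\hbox{and}\qquad a_l=\frac{\Omega((1+\kappa)t_l)}{(1+\kappa)t_l}.
$$
Since $0\leq a_l\leq2$, there is $l\leq2/\kappa$ such that $a_{l+1}\geq a_l-\kappa$. Let $t=t_l$ and $s=\gamma t$. Then $s_0\leq s\leq s_1:=2^{2/\kappa}s_0$. Set $D=\Omega((1+\kappa)t)$. We have $D\leq4t$ and
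$$
\Omega(2t)=2ta_{l+1}\geq\frac{2D}{1+\kappa}-2\kappa t\geq2D-10\kappa t.
$$
Hence there exist $z$ and $v$, with $\norm v_E\leq1$, such that $y_\pm=f(z\pm tv)$ satisfy $\norm{y_+-y_-}_p>2D-12\kappa t$. Choose $P$ such that
$$
\norm{P(y_+-y_-)P}_p>2D-12\kappa t\qquad\hbox{and}\qquad\norm{Qy_\pm Q}_p\leq\kappa t.
$$

Let $h$ be as in the statement and let $w=f(z+sh)$. Then $\norm{w-y_\pm}_p\leq D$. For one of the two signs, $\norm{P(w-y_\pm)P}_p\geq D-6\kappa t$. The pinching inequality $\norm{PaP}_p^p+\norm{QaQ}_p^p\leq\norm a_p^p$ gives, for that sign,
$$
\norm{Q(w-y_\pm)Q}_p^p\leq D^p-(D-6\kappa t)_+^p\leq6pD^{p-1}\kappa t\leq48\kappa t^p.
$$
Thus $\norm{QwQ}_p\leq49\kappa^{1/p}t\leq98\gamma^{r/p-1}s\leq\delta s$.
\end{proof}

The space $S^pP$ is isomorphic to a Hilbert space, with a constant that depends on the rank of $P$, which we do not control. Concentration removes this dependence. We write $\E_\varepsilon$ for the average over all signs.

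\begin{lemma}\label{Columns}
Fix $P$, integers $n,d\geq1$ and $\Lambda,\eta>0$. If $N$ is large enough, the following holds. Let $a_1,\ldots,a_d\colon U(n)^N\to S^pP$ be identically distributed Borel maps such that $\norm{a_j(x)}_p\leq\Lambda$ for all $x$, and $\norm{a_j(x)-a_j(x')}_p\leq4$ whenever $|x-x'|_2\leq\eta$. Then
$$
\Bigl(\E_\varepsilon\int\Bigl\Vert\sum_j\varepsilon_ja_j(x)\Bigr\Vert_p^p\,dx\Bigr)^{1/p}\leq\sqrt d\,(\Lambda+1)+4d+1.
$$
\end{lemma}

\begin{proof}
The set $\mathcal C=\{a^*a\,:\,a\in S^pP,\ \norm a_p\leq\Lambda\}$ is a compact subset of the finite dimensional algebra $PB(\ell^2)P$. If $c_0\in\mathcal C$ and $D=c_0+\epsilon P$ with $\epsilon>0$ small, then $\norm{D^{1/2}}_p\leq\Lambda+1$ and $\{c\in\mathcal C:c\leq D\}$ is a neighborhood of $c_0$. Finitely many of these sets, say $m$, cover $\mathcal C$, and $m$ does not depend on $N$. As the $a_j$ have the same distribution, there is one such $D$ for which all the sets
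$$
V_j=\{x\,:\,a_j(x)^*a_j(x)\leq D\}
$$
have measure at least $1/m$. Let $V$ be the intersection of their open $\eta$-neighborhoods. By Lemma \ref{Concentration}, the complement of $V$ has measure at most $(d\Lambda)^{-p}$ for large $N$. Its contribution to the left-hand side is then at most $1$.

Let $x\in V$. There exist $a_j'\in S^pP$ with $\norm{a_j(x)-a_j'}_p\leq4$ and $a_j'^*a_j'\leq D$. The function $c\mapsto\tr(c^{p/2})$ is concave and increasing on positive matrices. Hence
$$
\E_\varepsilon\Bigl\Vert\sum_j\varepsilon_ja_j'\Bigr\Vert_p^p\leq\tr\Bigl(\sum_ja_j'^*a_j'\Bigr)^{p/2}\leq\tr(dD)^{p/2}\leq\bigl(\sqrt d\,(\Lambda+1)\bigr)^p.
$$
The result follows from the triangle inequality.
\end{proof}

\begin{proposition}\label{NoMap}
Let $K$ be the constant of Theorem \ref{Growth} and let $R\geq1$.
\begin{itemize}
\item[(1)] For some $m\geq1$, there is no $(K,R)$-map from $L^q(0,1;S^q_m)$ into $S^p$.
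\item[(2)] If $q\neq p$, then for some $m\geq1$, there is no $(K,R)$-map from $\ell^q(S^q_m)$ into $S^p$.
\end{itemize}
\end{proposition}

\begin{proof}
We first dispose of (2) when $q<p$. Choose $d$ with $2d^{1/p-1/q}<1/(16R)$, and take $\tau,s_0$ from Theorem \ref{Growth}. Take $s\geq s_0$ with $s\tau d^{-1/q}\geq1$, and let $m=n=2k$, with $k$ as in that theorem. If $f$ is a $(K,R)$-map on $S^q_n$, the theorem applies to $\psi(x)=f(sn^{-1/q}x)$, with $N=1$. By \eqref{Ej}, $\norm{c_j}\leq2s\tau d^{-1/q}$. Noncommutative $L^p$-spaces have type $p$ with constant $1$, so $\norm{\sum_j\varepsilon_jc_j}\leq2s\tau d^{1/p-1/q}$ for some signs. This contradicts \eqref{Lower}.

We now treat (1), with $r=2$, and (2) for $q>p$, with $r=q$. The parameters are chosen in the following order. Take $d$ with $2d^{1/2-1/q}\leq1/(64R)$. Take $\tau,s_0$ from Theorem \ref{Growth}, and increase $s_0$ so that $14d\leq s_0\tau/(64R)$. Let $\delta=\tau/(128Rd)$ and take $\gamma,s_1$ from Lemma \ref{Midpoint}. Finally let $k\geq s_1^8$ be a multiple of $2d$, and let $n=2k$.

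In case (1), let $X=L^q(0,1;S^q_{2n})$, where we normalize the trace of $M_{2n}$, and let $E=L^\infty(0,1;M_{2n})$. In case (2), let $X=E=\ell^q(S^q_n)$. Suppose that $f\colon X\to S^p$ is a $(K,R)$-map. Since $\norm{\,\cdot\,}_X\leq\norm{\,\cdot\,}_E$, Lemma \ref{Midpoint} applies to $f|_E$ and provides $s,z,v,P$. We claim that for every $N$ there is a map $\iota\colon G=U(n)^N\to E$ such that
\begin{equation}\label{Iota}
\norm{\iota(x)-\iota(y)}_X=|x-y|_q\qquad\hbox{and}\qquad\norm{v\pm\gamma\iota(x)}_E\leq1+2\gamma^r.
\end{equation}

In case (2), choose a tail of the $\ell^q$-sum on which $v$ has norm at most $\gamma^q$. Let $\iota(x)$ be $(nN)^{-1/q}x$, placed in $N$ fixed coordinates of this tail. Then $\norm{v\pm\gamma\iota(x)}_E\leq(1+\gamma^q)^{1/q}+\gamma^q$, and \eqref{Iota} follows.

In case (1), the algebra $E$ is finite, so $v=ua$ with $u$ unitary and $0\leq a\leq1$. Divide $(0,1)$ into $N$ equal intervals. Let $H(x)\in E$ be equal to
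$$
\begin{pmatrix}0&x_j\\x_j^*&0\end{pmatrix}
$$
on the $j$-th interval, and set $\iota(x)=iuH(x)$. The equality in \eqref{Iota} is clear. Let $H=H(x)$, which is a self-adjoint unitary. Let $\zeta$ be a unit vector in a Hilbert space on which $E$ acts, and let $\rho=\norm{(1-a)\zeta}$. We have $\norm{a\zeta}^2\leq1-\rho^2$ and ${\rm Re}(\zeta\,|\,iH\zeta)=0$. Therefore
$$
\norm{(a\pm i\gamma H)\zeta}^2=\norm{a\zeta}^2+\gamma^2\pm2\gamma\,{\rm Re}\bigl((a-1)\zeta\,|\,iH\zeta\bigr)\leq1-\rho^2+\gamma^2+2\gamma\rho\leq1+2\gamma^2.
$$
This proves the claim.

Set $\psi(x)=f(z+s\iota(x))$. This is a $(K,R)$-map on $G$ for the metric $s|x-y|_q$, and $\norm{Q\psi(x)Q}_p\leq\delta s$ for all $x$. Note that $s$ and $P$ do not depend on $N$. Consider the maps $c_j$ of Theorem \ref{Growth} on $G\times G=U(n)^{2N}$. They are identically distributed, because the $E_j$ are conjugate. They are bounded by $\Lambda=1+s\tau d^{-1/q}$. They vary by at most $4$ between two points of $U(n)^{2N}$ at distance at most $1/(2s)$ for $|\cdot|_2$.

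Write $c_j=c_jP+Pc_jQ+Qc_jQ$. The last term has norm at most $2\delta s$. For large $N$, Lemma \ref{Columns} applies to the maps $c_jP$ and to the maps $(Pc_jQ)^*=Qc_j^*P$. With \eqref{Lower}, we obtain
$$
\frac{s\tau}{16R}\leq2\bigl(\sqrt d\,(\Lambda+1)+4d+1\bigr)+2d\delta s\leq2s\tau d^{1/2-1/q}+14d+2d\delta s\leq\frac{3s\tau}{64R}.
$$
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
\

\noindent
\underline{$(iii)\Rightarrow(i)$ and $(ii)$:} If $\M$ is subhomogeneous, then $L^q(\M)$ is isomorphic to a separable commutative $L^q$-space. As recalled in Section 1, it therefore embeds both coarsely and uniformly into $\ell^p\subset S^p$. If $\M_1$ is atomic with separable predual, then $\ell^p\oplus_pL^p(\M_1)$ is isometric to a space of block diagonal operators in $S^p$. These two facts give (i) and (ii).

\smallskip
\noindent
\underline{$(i)$ or $(ii)\Rightarrow(iii)$:} Let $K$ be as in Theorem \ref{Growth}. By Lemma \ref{Gap}, there is a $(K,R)$-map from $L^q(\M)$ into $S^p$ for some $R$. Its restriction to any subspace is again a $(K,R)$-map. Assume that $\M$ is not subhomogeneous. Lemma \ref{Subspaces}(2) and Proposition \ref{NoMap}(2) show that $q=p$. Lemma \ref{Subspaces}(1) and Proposition \ref{NoMap}(1) show that $\M_d$ is subhomogeneous. Since $\M=\M_d\oplus\M_a$, we obtain (iii).
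\end{proof}

\begin{corollary}\label{Examples}
Let $1\leq p<2$. None of the following spaces embeds coarsely or uniformly into $S^p$:
\begin{itemize}
\item[(1)] $L^p(0,1;S^p)$;
\item[(2)] $L^p(\M)$, where $\M$ is a factor of type {\rm II} or {\rm III} with separable predual;
\item[(3)] $S^q$ and $\Sigma^q$, where $1\leq q<2$ and $q\neq p$.
\end{itemize}
\end{corollary}

\begin{remark}
The remaining finite values of $q$ are covered by earlier results. If $q=2$, then $L^q(\M)$ is a Hilbert space and embeds into $S^p$. If $q>2$ and $\M$ is infinite dimensional, then $L^q(\M)$ contains $\ell^q$, so it embeds neither coarsely nor uniformly into $S^p$, by \cite{MN,JLW}. In particular, for $1\leq p<2$ and $1\leq q<\infty$, the space $S^q$ embeds coarsely or uniformly into $S^p$ if and only if $q\in\{p,2\}$.
\end{remark}

\begin{remark}
Let $1\leq p<2$. A separable metric space embeds coarsely into $\ell^p$ as soon as its finite subsets do so with common functions $\rho_1,\rho_2$. This follows from \cite{No} and an ultraproduct argument in Hilbert space. Corollary \ref{Examples}(1) shows that this finite determination fails for $S^p$.
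\end{remark}

\section{A characterization of embeddability into $\Sigma^p$}

We regard $\Sigma^p$ as a space of block diagonal operators in $S^p$. In Lemma \ref{Midpoint} we now use the projections $P$ onto the first finitely many blocks. Then $w=PwP+QwQ$ for all $w\in\Sigma^p$.

\begin{theorem}\label{Blocks}
Let $1\leq p,q<2$ and let $\M$ be a von Neumann algebra with separable predual. The following are equivalent.
\begin{itemize}
\item[(i)] $L^q(\M)$ embeds coarsely into $\Sigma^p$.
\item[(ii)] $L^q(\M)$ embeds uniformly into $\Sigma^p$.
\item[(iii)] Either $\M$ is subhomogeneous, or $q=p$ and $\M$ is the direct sum of a subhomogeneous algebra and a finite atomic algebra.
\end{itemize}
\end{theorem}

\begin{proof}
\

\noindent
\underline{$(iii)\Rightarrow(i)$ and $(ii)$:} Argue as for Theorem \ref{Main}, noting that $\ell^p\oplus_pL^p(\M_1)$ embeds isometrically into $\Sigma^p$ when $\M_1$ is a countable direct sum of matrix algebras.

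\smallskip
\noindent
\underline{$(i)$ or $(ii)\Rightarrow(iii)$:} An atomic algebra which is not finite has $B(\ell^2)$ as a direct summand. By Theorem \ref{Main} and Lemma \ref{Gap}, it thus suffices to show that there is no $(K,R)$-map from $S^p$ into $\Sigma^p$, where $K=K(p,p)$ and $R$ is arbitrary. Suppose that there is one.

Take $\tau,s_0$ from Theorem \ref{Growth}, with $q=p$ and $d=1$, and increase $s_0$ so that $8\leq s_0\tau/(64R)$. Let $\delta=\tau/(128R)$ and take $\gamma,s_1$ from Lemma \ref{Midpoint}, with $r=2$. Let $k\geq s_1^8$ be even and let $n=2k$. Let $X$ be the space of all operators $\ell^2\to\ell^2_n$, with the norm $n^{-1/p}\norm{\,\cdot\,}_p$, and let $E$ be the same space with the operator norm. Since $X$ is isometric to a subspace of $S^p$, we have a $(K,R)$-map $f\colon X\to\Sigma^p$. Since $\norm{\,\cdot\,}_X\leq\norm{\,\cdot\,}_E$, Lemma \ref{Midpoint} provides $s,z,v,P$.

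Write $v=v'+v''$, where $v'$ consists of the first finitely many columns of $v$ and $\norm{v''}_\infty\leq\gamma^2$. For $x\in U(n)^N$, let $\iota(x)$ be the block row $N^{-1/2}(x_1\ \cdots\ x_N)$, placed in the $nN$ columns which follow those of $v'$. Then $\iota(x)\iota(x)^*=1$ and $v'\iota(x)^*=0$, so
$$
\norm{v\pm\gamma\iota(x)}_\infty\leq(1+\gamma^2)^{1/2}+\gamma^2\leq1+2\gamma^2.
$$
Hence $\varphi(x)=f(z+s\iota(x))$ satisfies $\norm{Q\varphi(x)Q}_p\leq\delta s$. We also have $\norm{\iota(x)-\iota(x')}_X\leq|x-x'|_2$. Thus $\varphi$ varies by at most $2$ between points at distance at most $1/s$.

The values of $P\varphi P$ lie in a bounded subset of a finite dimensional space, and this subset does not depend on $N$. Cover it by finitely many balls of radius $1$. For one of the centers $c$, the set where $\norm{P\varphi P-c}_p\leq1$ has measure bounded below independently of $N$. By Lemma \ref{Concentration}, $\norm{P\varphi P-c}_p\leq3$ outside a set whose measure tends to $0$ as $N\to\infty$. For large $N$, we deduce that
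\begin{equation}\label{Constant}
\norm{\varphi-c}_{L^p(U(n)^N;S^p)}\leq\delta s+4.
\end{equation}

For $g\in U(n)$, let $\psi(g)\in L^p(U(n)^N;S^p)$ be the function $x\mapsto\varphi(gx)$, where $gx=(gx_1,\ldots,gx_N)$. The map $\psi$ is continuous. Moreover,
$$
\norm{\iota(gx)-\iota(g'x)}_X=\norm{(g-g')\iota(x)}_X=|g-g'|_p.
$$
So $\psi$ is a $(K,R)$-map on $U(n)$ for the metric $s|g-g'|_p$. By Theorem \ref{Growth}, applied to a single factor $U(n)$, the range of $\psi$ has diameter at least $s\tau/(16R)$. On the other hand, by \eqref{Constant} and the invariance of Haar measure, this diameter is at most $2\delta s+8\leq s\tau/(32R)$. This is a contradiction.
\end{proof}

\begin{corollary}
Let $1\leq p<2$. In the chain of isometric inclusions
$$
\Sigma^p\subset S^p\subset L^p(0,1;S^p),
$$
the three spaces are finitely representable in one another, but none of them embeds coarsely or uniformly into a preceding one.
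\end{corollary}

\begin{remark}
Theorems \ref{Main} and \ref{Blocks} concern atomic targets, and the compactness arguments above depend on this. Haagerup, Rosenthal and Sukochev \cite{HRS} proved that for $1\leq p<2$, the space $S^p$ does not embed linearly into the $L^p$-space of a finite von Neumann algebra. We do not know whether it embeds coarsely or uniformly into such a space.
\end{remark}

\end{document}
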